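# The pluricomplex Green function with a pole near the boundary: a counterexample and the critical index

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a bounded hyperconvex domain in $\mathbb C^n$, $n\ge2$, the pluricomplex Green function need not tend to zero as its pole approaches the boundary. Convergence can fail even if the boundary is smooth and strongly pseudoconvex except at one point. We also find the critical log-hyperconvexity index: locally uniform convergence holds when the index exceeds $n-1$, and it can fail when the index equals $n-1$.

## 1. Introduction

Let $\Omega\subset\mathbb C^n$ be a bounded domain with boundary distance $\delta$. It is *hyperconvex* if it carries a continuous negative plurisubharmonic (psh) function tending to $0$ at $\partial\Omega$. We call such a function an exhaustion. The pluricomplex Green function is
$$g_\Omega(z,w)=\sup\{v(z):v\in \mathrm{PSH}(\Omega),\ v\le0,\ v\le\log|\cdot-w|+O(1)\}.$$
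For hyperconvex $\Omega$, Demailly [De] proved that $g_\Omega(z,w)\to0$ as $z\to\partial\Omega$. A long-standing problem asks whether the same holds when the pole moves (see [Co, CCW] and the survey [B3]). That is, does every bounded hyperconvex domain satisfy
$$\lim_{w\to\partial\Omega}\ \sup_{z\in K}|g_\Omega(z,w)|=0\quad\text{for every compact }K\subset\Omega\,?\tag{G}$$
For $n=1$ this follows from the symmetry of $g_\Omega$.

### Previous results

Weaker forms of (G) hold on every bounded hyperconvex domain. Convergence in measure underlies the Bergman completeness theorem of Błocki–Pflug [BP] and Herbort [H1]. Carlehed–Cegrell–Wikström [CCW] proved that, for $p\in\partial\Omega$, $\limsup_{w\to p}g_\Omega(z,w)=0$ for $z$ outside a pluripolar set. Czyż [Cz] proved convergence in capacity. Chen–Xiong [CX] give recent quantitative estimates of this kind.

Property (G) itself has required extra hypotheses. Coman [Co] assumed psh peak functions with a growth condition, and Herbort [H2] assumed a Hölder continuous exhaustion; see also [DH, B2]. Chen's estimates [Ch] need only an exhaustion with $-\varrho\le C\delta^\eta$ for some $\eta>0$.

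Chen and Zheng [CZ] introduced the *log-hyperconvexity index* $\alpha_l(\Omega)$. It is the supremum of those $\alpha$ for which some exhaustion satisfies
$$-\varrho\le C(\log 1/\delta)^{-\alpha}\quad\text{near }\partial\Omega.\tag{1}$$
Their estimates, the strongest of this type known to us, yield (G) when
$$\alpha_l(\Omega)>\tfrac12\Big(n-1+\sqrt{(n-1)(n+3)}\Big).$$

### New results

We answer the problem negatively, even for pointwise convergence.

**Theorem 1.** For every $n\ge2$ there are a bounded hyperconvex domain $\Omega\subset\mathbb C^n$ containing $0$, a point $p\in\partial\Omega$, and points $w_k\in\Omega$ tending to $p$, such that
$$g_\Omega(0,w_k)<-1\quad\text{for all }k.$$
Moreover, $\partial\Omega\setminus\{p\}$ is $C^\infty$ and strongly pseudoconvex, and $p$ has a peak function that is continuous and psh on $\mathbb C^n$.

The next two theorems show that the critical index is exactly $n-1$.

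**Theorem 2.** Suppose that $\Omega$ has an exhaustion satisfying (1) with $\alpha>n-1$. Then (G) holds. For every compact $K\subset\Omega$ and all $w$ near $\partial\Omega$,
$$\sup_{z\in K}|g_\Omega(z,w)|\le C_K\big(\log 1/\delta(w)\big)^{-(\alpha-n+1)/n}.$$

**Theorem 3.** For every $n\ge2$ there is a psh function $\varrho$ on $\mathbb C^n$, with modulus of continuity $O((\log1/t)^{-\alpha})$ for every $\alpha<n-1$, such that (G) fails on a bounded component $\Omega$ of $\{\varrho<0\}$. This domain is hyperconvex and $\alpha_l(\Omega)=n-1$.

Bounded pseudoconvex domains with continuous boundary were recently shown to be hyperconvex; see Wang–Yang [WY]. That paper also reports that its estimate, combined with a result of Xiong, gives $-\varrho\le C\delta^\eta$ for Hölder boundaries, so that (G) holds in that case. This conclusion does not extend to continuous boundaries.

**Corollary 4.** For $n\ge3$, property (G) fails on:

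1. a bounded pseudoconvex Hartogs domain whose boundary is locally a graph with modulus of continuity $O((\log1/t)^{-\alpha})$ for every $\alpha<n-2$;
2. a bounded pseudoconvex balanced domain with continuous Minkowski function.

We do not decide whether (1) with $\alpha$ exactly $n-1$ implies (G), or whether Corollary 4 holds for $n=2$.

### Method

Dao and Nguyen [DN] prove continuity of obstacle envelopes by transporting an envelope with a small deformation, comparing only on an overlap, and gluing by a maximum. For translations this idea goes back to Walsh [Wa]. They then use pluripolar perturbations to locate the set where convergence of envelopes may fail.

For Theorem 2 we transport and glue at infinitely many scales, with a different translation at each scale. Each translation is selected by Błocki's inequality, as in [H2, B2]. For Theorem 1 we use pluripolar perturbations to push the boundary towards the pole while keeping nearly extremal discs inside the domain. Theorem 3 makes this quantitative by gluing along nested algebraic curves, in the spirit of Wermer [We].

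## 2. Tools

We use the same definition of $g_W$ for any bounded open set $W$. The function $g_W(\cdot,w)$ is psh and vanishes off the component containing $w$. Green functions decrease under inclusions and holomorphic maps, and $g_{W_k}\downarrow g_W$ if $W_k\uparrow W$. If $B(w,s)\subset W$, then $g_W(z,w)\le\log(|z-w|/s)$ on this ball. If $\operatorname{diam}W\le1$, then $g_W(z,w)\ge\log|z-w|$.

**(T1) Gluing.** Let $\operatorname{diam}W\le1$ and $\overline B(w,s)\subset W$. If $\psi\le0$ is psh on $W$ and $\psi<\log s$ on $\partial B(w,s)$, then $\psi\le g_W(\cdot,w)$ outside the ball. Indeed, the function equal to $\log|z-w|$ in the ball and to $\max(\psi,\log|z-w|)$ outside is a competitor.

**(T2) Poletsky's disc formula** [E]. For $z\ne w$ in a bounded domain $W$,
$$g_W(z,w)=\inf_f\sum_{\lambda\in\mathbb D,\ f(\lambda)=w}\operatorname{ord}_\lambda(f-w)\log|\lambda|.$$
Here $f$ is holomorphic near $\overline{\mathbb D}$, with $f(\overline{\mathbb D})\subset W$ and $f(0)=z$.

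**(T3) Demailly** [De]. Let $W$ be bounded and hyperconvex. Then $g=g_W(\cdot,w)$ is continuous off $w$ and tends to $0$ at $\partial W$. For $0<s<1$, the measure $(dd^c\max(g,\log s))^n$ has mass $(2\pi)^n$ and is supported on $\{g=\log s\}$.

**(T4) Błocki** [B1]. If $b,v\le0$ are bounded psh functions on a bounded domain and $b\to0$ at the boundary, then
$$\int|b|^n(dd^cv)^n\le n!\,\|v\|_\infty^{n-1}\int|v|\,(dd^cb)^n.$$

**(T5) Richberg** [R]. A continuous strictly psh function on an open set can be approximated, within any positive continuous error function, by a smooth strictly psh function.

## 3. Proof of Theorem 1

The following lemma moves the pole at a cost that does not depend on how thin the domain is around a given disc.

**Lemma 5.** Let $f$ be holomorphic near $\overline{\mathbb D}$. Let $\beta$ be a finite Blaschke product with $0<|\beta(0)|<1$ and $|f-w|\le C|\beta|$ on $\overline{\mathbb D}$. Suppose that $|w'-w|\le\tau$, where $0<\tau<\min(|\beta(0)|,s/(C+1))$. Then every bounded domain $W\supset f(\overline{\mathbb D})\cup B(w,2s)$ satisfies
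$$g_W(f(0),w')\le\frac{\log((C+1)\tau/s)}{\log\tau}\,\log|\beta(0)|.$$

*Proof.* The subharmonic function $g_W(f(\cdot),w')$ is nonpositive. Where $|\beta|=\tau$ we have $|f-w'|\le(C+1)\tau$. Since $B(w',s)\subset W$, the function is at most $\log((C+1)\tau/s)$ there. Compare it with the stated multiple of $\log|\beta|$ on $\{\tau<|\beta|<1\}$. ∎

**Induction.** We construct continuous psh functions $u_1\le u_2\le\cdots$ on $\mathbb C^n$ and points $w_k\ne0$. Writing $W_k$ for the component of $\{u_k<0\}$ containing $0$, we require
$$w_k\in W_k,\qquad g_{W_k}(0,w_k)<-1.$$
Put $\varepsilon_k=-u_k(w_k)>0$. Start with $u_1=|z|^2-1$ and $0<|w_1|<1/e$.

Given $u_k$ and $w_k$, (T2) provides a disc $f_k$ in $W_k$ with $f_k(0)=0$ and
$$f_k(\zeta)=w_k+h(\zeta)\prod_i(\zeta-\lambda_i),\qquad 0<|\lambda_i|<1,\qquad\sum_i\log|\lambda_i|<-1.\tag{2}$$
Replacing $h$ by a Taylor polynomial of high degree, we may take $f_k$ to be polynomial.

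Any two polynomials in one variable are algebraically dependent. Since $n\ge2$, there is therefore a polynomial $P_k\not\equiv0$ vanishing on $f_1(\mathbb C)\cup\dots\cup f_k(\mathbb C)$. Normalize it so that $|P_k|\le1$ on $B(0,k)$. For a number $\eta>0$ to be chosen, set
$$v_k=\max(0,\,1+\eta\log|P_k|),\qquad u_{k+1}=u_k+\tfrac12\varepsilon_kv_k.$$

Choose $s$ such that $u_k<-\varepsilon_k/2$ on $B(w_k,2s)$. This ball lies in the unit ball, where $v_k\le1$. Also $v_k=0$ on $f_k(\mathbb C)$. Hence
$$f_k(\overline{\mathbb D})\cup B(w_k,2s)\subset W_{k+1}\quad\text{for every }\eta>0.$$
By Lemma 5 and (2), there is a neighbourhood of $w_k$, **independent of $\eta$**, on which $g_{W_{k+1}}(0,\cdot)<-1$. In it choose $w_{k+1}$ with
$$P_k(w_{k+1})\neq0,\qquad |w_{k+1}-w_k|<2^{-k},\qquad u_k(w_{k+1})>-\tfrac98\varepsilon_k.$$
Then $w_{k+1}\ne0$, because $P_k(0)=0$. Now choose $\eta$ so small that $v_k(w_{k+1})\ge3/4$. This gives $\varepsilon_{k+1}\le\frac34\varepsilon_k$ and completes the induction.

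**The limit.** The $u_k$ converge locally uniformly to a continuous function $u\ge|z|^2-1$, and $u-|z|^2$ is psh. For $j\ge k$ the function $v_j$ vanishes on $f_k(\mathbb C)$. Thus $u=u_k<0$ on $f_k(\overline{\mathbb D})$, and in particular $u(w_k)=-\varepsilon_k\to0$. So $u(p)=0$ at the point $p=\lim w_k$.

**Smoothing.** By (T5) there is a smooth psh function $\psi$ on $\mathbb C^n\setminus\{p\}$ with
$$\big|\psi-u+\tfrac12|z-p|^2\big|\le\tfrac18|z-p|^2.$$
Setting $\psi(p)=0$ extends it to a continuous psh function on $\mathbb C^n$. By Sard's theorem, choose $c\in(1/8,1/4)$ such that $-c$ is a regular value of $\psi/|z-p|^2$. Put $\varrho=\psi+c|z-p|^2$. Then
$$u-\tfrac12|z-p|^2\le\varrho\le u.$$

The component $\Omega$ of $\{\varrho<0\}$ containing $0$ is therefore bounded and hyperconvex. It contains every $f_k(\overline{\mathbb D})$, so (2) and (T2) give $g_\Omega(0,w_k)<-1$. Since $\varrho(p)=0$, we have $p\in\partial\Omega$. At every other boundary point, $\varrho$ is smooth and strictly psh with $d\varrho\ne0$. Finally, $\psi\le-c|z-p|^2$ on $\overline\Omega$, so $\psi$ peaks at $p$. ∎

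## 4. Proof of Theorem 2

Rescale so that $\operatorname{diam}\Omega\le1$. Let $2s=\operatorname{dist}(K,\partial\Omega)$. A fixed multiple of $\varrho$ is less than $\log s$ on the closed $s$-neighbourhood of $K$. By (T1) and (1),
$$|g_\Omega(y,x)|\le C_K(\log1/\delta(y))^{-\alpha}\qquad(x\in K,\ y\text{ near }\partial\Omega).\tag{3}$$

Fix $x\in K$, and let $d=\delta(w)<\min(1/9,s)$ be small. Write
$$g=g_\Omega(\cdot,w),\qquad r_k=d^{\,2^k},\qquad\gamma_k=\max(g,\log r_{k+1})\qquad(k\ge0).$$
For $k\ge1$ put $\Omega_k=\{\delta>r_k\}$ and $g_k=g_{\Omega_k}(\cdot,w)$. Define the envelopes
$$b_k=\sup\{v\in\mathrm{PSH}(\Omega):v\le0,\ v\le\gamma_k\text{ on }\{\delta<3r_k\}\}.$$

We have $b_k\ge\gamma_k$, with equality on the open set $\{\delta<3r_k\}$. The upper regularization of $b_k$ is thus a competitor, so $b_k$ is a bounded psh function. It equals $\gamma_k$ near $\partial\Omega$, so $(dd^cb_k)^n$ has mass $(2\pi)^n$. It is maximal on $\{\delta>3r_k\}$, so this mass lies in $\{\delta\le3r_k\}$.

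**Step 1: transport and gluing.** We claim that, for arbitrary vectors $\tau_k$ with $|\tau_k|\le r_{k+1}$,
$$g(x)\ge3\sum_{k\ge0}b_k(x+\tau_k).\tag{4}$$

The translates $\gamma_k(\cdot+\tau_k)$ and $b_k(\cdot+\tau_k)$ are psh on $\Omega_{k+1}$. If $|z-w|=d^2$, then $|z+\tau_k-w|\le2d^2$. Since $B(w,d)\subset\Omega$, it follows that
$$3\gamma_k(z+\tau_k)\le3\log(2d)<\log d^2.$$
By (T1),
$$3\gamma_k(\cdot+\tau_k)\le g_{k+1}\quad\text{on }\Omega_{k+1}\setminus\overline B(w,d^2).\tag{5}$$
Since $b_0=\gamma_0$ on $\overline B(w,2d^2)$, the same argument gives $3b_0(x+\tau_0)\le g_1(x)$.

Now let $k\ge1$. The strip $\{r_k<\delta<2r_k\}$ misses $\overline B(w,d^2)$, and $b_k(\cdot+\tau_k)=\gamma_k(\cdot+\tau_k)$ on it. By (5), the function
$$\max\big(g_k+3b_k(\cdot+\tau_k),\ g_{k+1}\big),$$
defined on $\Omega_k$, equals $g_{k+1}$ on the strip. Extended by $g_{k+1}$, it is a nonpositive psh function on $\Omega_{k+1}$ with a logarithmic pole at $w$. Therefore
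$$g_k(x)+3b_k(x+\tau_k)\le g_{k+1}(x).$$
Summing, and using $g_k\downarrow g$, proves (4).

**Step 2: choice of translations.** Apply (T4) to $b_k$ and $v=\max(g_\Omega(\cdot,x),\log r_{k+1})$. By (T3), the measure $(dd^cv)^n$ has mass $(2\pi)^n$ and is supported in $\overline B(x,r_{k+1})$. Hence some $\tau_k$ with $|\tau_k|\le r_{k+1}$ satisfies
$$|b_k(x+\tau_k)|^n\le n!\,(\log1/r_{k+1})^{n-1}\sup_{\delta\le3r_k}|g_\Omega(\cdot,x)|.$$
By (3), the right side is at most $C_K'(2^k\log1/d)^{n-1-\alpha}$. Since $\alpha>n-1$, inserting this in (4) and summing a geometric series proves the theorem. ∎

## 5. Proof of Theorem 3

Put $m=n-1$ and write $z=(x,y_1,\dots,y_m)$, with the index of $y$ read modulo $m$. Let $\|z\|$ be the maximum norm, $\Delta$ the open unit polydisc, and $\|P\|_\Delta=\sup_\Delta|P|$.

Fix a large integer $k_0$, depending only on $n$. The numerical inequalities below hold once $k_0$ is large enough. For $k\ge k_0-m$ set
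$$D_k=2^k,\qquad L_k=(k!)^2,\qquad r_k=e^{-L_k},\qquad M_k=d_kL_{k+m+1},$$
where $d_k=1$ for $k<k_0$ and $d_k=D_kd_{k-m}$ for $k\ge k_0$. Set $a_{k_0}=1$ and $a_{k+1}=16a_k/D_k$. Then
$$M_{k-m}\ge L_{k+1},\qquad D_kM_{k-m}=d_kL_{k+1}\le M_k/300,$$
and
$$\log_2a_k=-\frac{k^2}2+O(k),\qquad\log_2M_k=\frac{k^2}{2m}+O(k\log k).\tag{6}$$
The ratio of these two growth rates will give the index $m$.

### 5.1. Towers of polynomials

Given $\xi\in[0,1/2]$ and numbers $c_k\in[0,1/4]$, put $\sigma_k=(y_k-\xi)/x$. The *tower* with these data is defined by $s_k=\sigma_k$ for $k_0-m\le k<k_0$, and
$$t_k=e^{M_{k-m}}(s_{k-m}-c_{k-m}),\qquad s_k=t_k^{D_k}+\frac{x\,t_k}{r_k}-1\qquad(k\ge k_0).$$
Both $t_k$ and $s_k$ are polynomials in $(x,\sigma_k)$. In the variable $\sigma_k$, the polynomial $s_k$ has degree $d_k$ and a nonzero constant leading coefficient. By induction,
$$T_k=x^{d_{k-m}}t_k\quad\text{and}\quad P_k=x^{d_k}s_k$$
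are polynomials in $(x,y_k)$ of degree at most $2d_k$. Put
$$N_k=\{z\in\Delta:x\ne0,\ |s_k|<1/2\},\qquad q_k=|x|/r_k.$$

**Lemma 6.** Let $k\ge k_0$ and $|x|\le1$.

(a) Suppose $|s_k|\le1/2$ at $(x,\sigma_k)$. Then $|t_k|\ge r_k/4$ and $|t_k|^{D_k}\le(q_k+2)^2$. If $q_k\le1/4$, then also $|t_k|^{D_k}\ge1/4$. For all $l<k$ with $l\equiv k\pmod m$,
$$|s_l-c_l|\le e^{-3M_l/4},\qquad|s_l|<1/2.$$
In particular $|\sigma_k|<1/2$.

(b) Both $\log\|T_k\|_\Delta$ and $\log\|P_k\|_\Delta$ are at most $3d_kL_{k+1}\le M_k/100$.

(c) On $\Delta\setminus N_k$ we have $|P_k|\ge\frac12\max(|x|,|y_k-\xi|)^{d_k}$.

*Proof.* (a) If $|t_k|\ge1$, the recursion gives $|t_k|^{D_k-1}\le q_k+2$, and the upper bound follows. If $|t_k|\le1$, it gives $1/2\le|t_k|^{D_k}+q_k|t_k|$, and both lower bounds follow. In either case $|t_k|\le3e^{L_k}\le e^{M_{k-m}/4}$. This proves the assertion for $l=k-m$, and we iterate.

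(b) Inductively, $\|P_{k-m}\|_\Delta+1\le e^{M_{k-m}}$. Hence $\|T_k\|_\Delta\le e^{2M_{k-m}}$ and $\|P_k\|_\Delta\le3e^{2D_kM_{k-m}}$.

(c) For $x\ne0$ and $|\sigma_k|\le1$ this is immediate. If $|s_{k-m}|\ge1$, then $|t_k|\ge4|s_{k-m}|/r_k$, so
$$|s_k|\ge\tfrac12|t_k|^{D_k}\ge|s_{k-m}|^{D_k}.$$
Thus $|s_k|\ge|\sigma_k|^{d_k}$ whenever $|\sigma_k|\ge1$. The case $x=0$, $y_k\neq\xi$ follows by continuity, and the remaining case is trivial. ∎

On $N_k$ consider the pluriharmonic function
$$\phi_k^0=\frac{\log\big(20q_k|t_k|^{D_k}\big)}{D_kL_k}.$$
By (a), it is positive where $q_k=1/4$ and negative where $q_k\le1/100$. Define $\phi_k=\phi_k^0$ where $q_k\ge1/4$, and $\phi_k=\max(\phi_k^0,0)$ where $q_k\le1/4$. This is a continuous psh function on $N_k$, and
$$\begin{gathered}-2\le\phi_k\le4/D_k,\qquad \phi_k=0\ \text{ if }q_k\le1/100,\\ \phi_k\le L_k^{-1}\log|t_k|+2/D_k\ \text{ if }q_k\ge1/4.\end{gathered}\tag{7}$$

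### 5.2. The main tower and the side towers

The *main tower* has $\xi=0$ and all $c_k=0$. We write its objects without superscripts.

We choose integers $k_0+m\le j_1<K_1<j_2<K_2<\cdots$ inductively. The $\nu$-th *side tower*, marked by a superscript $\nu$, has the data
$$\xi_\nu=r_{K_\nu+1},\qquad c_k=e^{-M_k/2}\ \text{ for }j_\nu-m<k\le j_\nu,\qquad c_k=0\ \text{ otherwise}.$$
For $k\le j_\nu$, the functions $s_k^\nu,t_k^\nu,P_k^\nu$ are obtained from $s_k,t_k,P_k$ by replacing $y_k$ with $y_k-\xi_\nu$. Since $r_{K+1}/r_K\to0$, we can take $K_\nu\ge j_\nu+m$ so large that, for $k_0\le k\le j_\nu$,
$$\begin{gathered}\|P_k^\nu-P_k\|_\Delta\le e^{-M_k},\\ |s_k^\nu-s_k|,\ |t_k^\nu-t_k|\le e^{-M_k}\quad\text{if }\ \frac{r_{K_\nu}}{100}\le|x|\le1,\ \ |y_k-\xi_\nu|\le|x|.\end{gathered}\tag{8}$$

Define
$$X_\nu=\{(x,\sigma)\in\mathbb D\times\mathbb C^m:s_k^\nu=0\text{ for }K_\nu-m<k\le K_\nu\},$$
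$$F_\nu(x,\sigma)=(x,\ \xi_\nu+x\sigma_1,\ \dots,\ \xi_\nu+x\sigma_m).$$
There is one equation for each $\sigma_i$, with constant leading coefficient. So $X_\nu$ is an analytic curve, finite and proper over the $x$-disc. The map $F_\nu$ sends the whole fibre over $x=0$ to
$$w_\nu=(0,\xi_\nu,\dots,\xi_\nu).$$
By Lemma 6(a), on $X_\nu$ we have
$$|\sigma_i|<\tfrac12,\qquad|s_k^\nu|\le2e^{-M_k/2},\qquad|t_k^\nu|\ge r_k/4\qquad(k_0\le k\le K_\nu).\tag{9}$$
In particular $F_\nu(X_\nu)\subset\Delta$ and $\|F_\nu\|\le|x|+\xi_\nu$.

### 5.3. Gluing

**Lemma 7.** For $k\ge k_0$ there is a psh function $v_k$ on $\Delta$ with $|v_k|\le3$, $v_k(0)=0$, and Lipschitz constant at most $e^{2M_k}$, with the following property. Whenever $k\le K_\nu$, on $X_\nu$ we have
$$\begin{gathered}v_k\circ F_\nu\le4/D_k,\qquad v_k\circ F_\nu=0\ \text{ if }|x|<r_k/100,\\ v_k\circ F_\nu\le L_k^{-1}\log|t_k^\nu|+1/6\ \text{ if }|x|\ge r_k/4.\end{gathered}\tag{10}$$

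*Proof.* Call the main tower *active* at every level $k$. Call the $\nu$-th side tower active if $j_\nu<k\le K_\nu$. At most two towers are active at level $k$. Put
$$B_k=\{z\in\Delta:|x|<r_k/100,\ |y_k|<r_k/100\}.$$
An active tower has $\xi\le r_{k+1}$. By Lemma 6(a), the part of its set $N_k$ where $|x|<r_k/100$ lies in $B_k$.

If the $\nu$-th side tower is active, then $N_k\cap N_k^\nu\subset B_k$. To see this, take $l\equiv k\pmod m$ with $j_\nu-m<l\le j_\nu$. At a common point,
$$|s_l|\le e^{-3M_l/4},\qquad|s_l^\nu-e^{-M_l/2}|\le e^{-3M_l/4}.$$
If $|x|\ge r_k/100$, this contradicts (8).

Let $U_k$ be the union of $B_k$ and the sets $N_k$ of the active towers. Their functions $\phi_k$, together with the function $0$ on $B_k$, agree on overlaps. They define a continuous psh function $\Phi_k$ on $U_k$ with $-2\le\Phi_k<1$.

Let $Q_k$ be the product of the polynomials $P_k$ of the active towers, and put
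$$\Psi_k=2+\frac{12}{M_k}\log|Q_k|.$$
By Lemma 6(b), $\Psi_k\le3$. Off $U_k$, Lemma 6(c) bounds each factor below by $\frac12(r_k/200)^{d_k}\ge e^{-M_k/100}$, so $\Psi_k>1$ there. Therefore
$$v_k=\max(\Phi_k,\Psi_k)\ \text{ on }U_k,\qquad v_k=\Psi_k\ \text{ on }\Delta\setminus U_k$$
is continuous and psh, with $-2\le v_k\le3$. Since $P_k(0)=0$, we have $v_k(0)=0$.

Next we bound the Lipschitz constant. Locally, $v_k$ is a maximum of some of the functions $0$, $\Psi_k$, and $\phi_k^0$ for an active tower. The function $\Psi_k$ contributes only where $\Psi_k\ge-2$, and there $|Q_k|\ge e^{-M_k}$. Up to a constant, $\phi_k^0$ is a linear combination of $\log|x|$ and $\log|T_k|$ with coefficients of modulus at most $d_k$. It contributes only where $|x|\ge r_k/100$ and $|t_k|\ge r_k/4$, and there $|x|,|T_k|\ge e^{-M_k}$. Lemma 6(b) and Bernstein's inequality $\|\partial_iP\|_\Delta\le\deg P\,\|P\|_\Delta$ now give the bound $e^{2M_k}$.

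Finally let $k\le K_\nu$ and $z\in F_\nu(X_\nu)$. By (8) and (9), one factor of $Q_k$ has modulus at most $3e^{-M_k/2}$ at $z$. Hence $\Psi_k(z)<-2$. There are three cases.

- If $|x|<r_k/100$, then $z\in B_k$ and $v_k(z)=0$.
- If $|x|\ge r_k/100$ and $k>j_\nu$, then $z\in N_k^\nu$ and $v_k(z)=\phi_k^\nu(z)$.
- If $|x|\ge r_k/100$ and $k\le j_\nu$, then (8) and (9) give $z\in N_k$ and $|t_k|\le2|t_k^\nu|$. Here $v_k(z)=\phi_k(z)$.

In each case (10) follows from (7). ∎

### 5.4. The defining function

We add one pluripolar perturbation for each curve. With $K=K_\nu$, put
$$h_\nu=\frac{\log|P_K^\nu/P_K^\nu(0)|}{5d_KL_{K+1}},\qquad E_\nu=\max(-a_K,\ a_{K+4}h_\nu).$$
Lemma 6(c) gives $|P_K^\nu(0)|\ge\frac12r_{K+1}^{d_K}$, so Lemma 6(b) gives $h_\nu\le1$ on $\Delta$. By Lemma 6(a) and (c), $P_K^\nu$ has no zeros in $\{\|z\|<\xi_\nu/2\}$. Harnack's inequality for $1-h_\nu$, applied on complex lines through $0$, yields
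$$E_\nu(z)\le a_{K+4}\min\big(1,\ 4\|z\|/r_{K+1}\big)\qquad(z\in\Delta).\tag{11}$$

The function $E_\nu$ is psh, $|E_\nu|\le a_K$, $E_\nu(0)=0$, and $E_\nu=-a_K$ on $F_\nu(X_\nu)$. We have $a_K/a_{K+4}\le D_K^4$. So wherever the second entry of the maximum contributes,
$$|P_K^\nu|\ge\exp(-6D_K^4d_KL_{K+1}).$$
As in Lemma 7, $E_\nu$ therefore has Lipschitz constant at most $\exp(D_K^4M_K)$.

Define
$$u=\sum_{k\ge k_0}a_kv_k+\sum_{\nu\ge1}E_\nu.$$
This function is continuous and psh on $\Delta$, with $|u|\le8$ and $u(0)=0$. If $|z-z'|=e^{-\ell}$, then
$$|u(z)-u(z')|\le\sum_k\min\big(8a_k,\ 2e^{D_k^4M_k-\ell}\big).$$
Split the sum at the first index $k^*$ with $D_{k^*}^4M_{k^*}>\ell/2$. By (6), it is at most
$$2k^*e^{-\ell/2}+16a_{k^*}\le\ell^{-m+o(1)}.$$

Set
$$\varrho=\max\big(u/20,\ \log\|z\|+\tfrac12\big)\ \text{ on }\Delta,\qquad\varrho=\log\|z\|+\tfrac12\ \text{ off }\Delta.\tag{12}$$
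The second entry dominates near $\partial\Delta$. So $\varrho$ is psh on $\mathbb C^n$ and has the required modulus of continuity. Also $\varrho(0)=0$ and $W:=\{\varrho<0\}\Subset\Delta$.

### 5.5. The Green function

Fix $\nu$ and write $K=K_\nu$. On $X_\nu$ put
$$H=\sum_{k=k_0+1}^{K}\frac{4L_{k-1}}{L_k}\log\frac{4|t_k^\nu|}{r_k},\qquad Y_\nu=\{\log|x|+1+H<0\}.$$
By (9), each summand is nonnegative on $X_\nu$ and pluriharmonic near it. Thus $Y_\nu$ is open and relatively compact in $X_\nu$, and it contains the fibre over $x=0$.

**Lemma 8.** We have $F_\nu(Y_\nu)\subset W$. At points of $Y_\nu$ with $|x|=e^{-3}$ we have $\varrho\circ F_\nu\le-c$, where $c>0$ is independent of $\nu$.

*Proof.* Let $z=F_\nu(x,\sigma)$ with $(x,\sigma)\in Y_\nu$. Then $\|z\|\le e^{-1}+\xi_\nu<1/2$, so the second entry in (12) is less than $-1/10$. It remains to estimate $u(z)$.

Let $l$ be the least index in $[k_0,K]$ with $|x|\ge r_l/100$. If there is none, put $l=K$. By (10),
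$$v_k(z)=0\ \text{ for }k<l,\qquad a_lv_l(z)\le a_{l+1}/4.$$

For $l<k\le K$ we have $|x|\ge r_{k-1}/100\ge r_k/4$. Hence $H<\log(1/|x|)\le\frac43L_{k-1}$. The $k$-th summand of $H$ then gives $\log|t_k^\nu|\le-\frac23L_k$, and (10) gives $v_k(z)\le-1/2$.

For the later terms,
$$\sum_{k>K}a_kv_k(z)+\sum_{\mu\ge\nu}E_\mu(z)\le6a_{K+1}-a_K+2a_{K+1}\le-a_{K+1}.$$
Use the term $k=l+1$ if $l<K$, and the last inequality if $l=K$. In both cases,
$$u(z)\le-\frac{a_{l+1}}4+\sum_{\mu<\nu}E_\mu(z).$$

By (11), the terms with $K_\mu\ge l-2$ contribute at most $2a_{l+2}\le a_{l+1}/16$. If there are terms with $K_\mu\le l-3$, then $l>k_0$, so $|x|<r_{l-1}/100$ and $4\|z\|\le r_{l-1}$. By (11), those terms contribute at most
$$r_{l-1}/r_{l-2}\le e^{-L_{l-1}/2}\le a_{l+1}/16,$$
where we used $a_{l+1}\ge2^{-l^2}$.

Thus $u(z)\le-a_{l+1}/8<0$. If $|x|=e^{-3}$, then $l=k_0$, which gives the uniform bound. ∎

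On the normalization of $Y_\nu$, consider
$$g_W(F_\nu,w_\nu)-\log|x|-1-H.$$
This function is subharmonic off the finite set $\{x=0\}$. It is bounded above near that set, because $\|F_\nu-w_\nu\|\le|x|$, so it extends subharmonically. Its upper limit at $\partial Y_\nu$ is at most $0$. The curve has no compact components, so the maximum principle gives
$$g_W(F_\nu,w_\nu)\le\log|x|+1+H\quad\text{on }Y_\nu.\tag{13}$$

We now select a point of $X_\nu$ over $x=e^{-3}$ by solving the recursion downwards. Start from $s_k^\nu=0$ for $K-m<k\le K$. Given a value $s_k^\nu$ of modulus at most $1/2$, with $k\ge k_0$, Rouché's theorem provides a root $t$ of
$$t^{D_k}+xt/r_k-1=s_k^\nu\quad\text{with}\quad|t|<2e^3r_k.$$
Set $s_{k-m}^\nu=c_{k-m}+e^{-M_{k-m}}t$. This value again has modulus at most $1/2$. The process ends with values of $\sigma_1,\dots,\sigma_m$, and at the resulting point
$$H\le\log(8e^3)\sum_{k>k_0}\frac4{k^2}\le1.$$
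The point therefore lies in $Y_\nu$. By (13) and Lemma 8, its image $z_\nu$ under $F_\nu$ satisfies
$$g_W(z_\nu,w_\nu)\le-1,\qquad\varrho(z_\nu)\le-c.$$

A subsequence of $(z_\nu)$ converges to a point of some component $\Omega$ of $W$. Since $g_W(z_\nu,w_\nu)<0$, the corresponding poles eventually lie in $\Omega$ as well. They tend to $0$, and $\varrho(0)=0$, so $0\in\partial\Omega$. Thus (G) fails on $\Omega$.

The function $\varrho$ is an exhaustion of $\Omega$, and its modulus of continuity gives $\alpha_l(\Omega)\ge n-1$. Theorem 2 gives the reverse inequality. ∎

## 6. Proof of Corollary 4

Take the function $\varrho$ from (12), constructed on $\mathbb C^{n-1}$, and its domain $\Omega$. In $\mathbb C^{n-1}\times\mathbb C$ define
$$\Omega'=\{(z,t):|t|^2+\varrho(z)<1\},\qquad\Omega''=\{h<1\},\qquad h(z,t)=|t|e^{\varrho(z/t)}.$$

The set $\Omega'$ is a bounded hyperconvex Hartogs domain over the polydisc $\{\|z\|<e^{1/2}\}$. Near a boundary point with $t\ne0$, after a rotation in $t$, it is given by
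$$\operatorname{Re}t<\big(1-\varrho(z)-(\operatorname{Im}t)^2\big)^{1/2}.$$
This graph has the asserted modulus of continuity. Near a boundary point with $t=0$, the domain is $\{\|z\|<e^{1/2-|t|^2}\}$, which has Lipschitz boundary there.

The function $h$ equals $e^{1/2}\|z\|$ where $\|z\|\ge|t|>0$. It therefore extends to a continuous, absolutely homogeneous psh function on $\mathbb C^n$ that vanishes only at the origin. So $\Omega''$ is a bounded pseudoconvex balanced domain with continuous Minkowski function $h$.

The map $z\mapsto(z,1)$ sends $\Omega$ into both domains and sends $0$ to a boundary point of each. Since Green functions decrease under holomorphic maps, (G) fails on both. ∎
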